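\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\che}{^{\vee}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
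\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[The Verlinde formula for dormant opers]
{The Verlinde formula for dormant opers of simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Main Results}

\subsection{}
Let $k$ be an algebraically closed field of characteristic $p$, and let $G$ be a simple group of adjoint type over $k$, of rank $l$ and Coxeter number $h$. We assume throughout that
\[
p>h.
\]
Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Lie algebras $\ft\subset\fb\subset\g$, and put $\fn=[\fb,\fb]$. Let $\Delta\supset\Delta_+$ be the roots and the positive roots, $W$ the Weyl group, $P\che\supset Q\che$ the coweight and coroot lattices, and $\rho$ half the sum of the positive coroots. We write $[x]$ for the image of $x\in\g$ in $\fc=\ft/W$. Set
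\[
W_p=W\ltimes pQ\che,\qquad
\Lam=\{\lam\in Q\che;\ 0<\bra\lam+\rho,\alpha\ket<p\text{ for all }\alpha\in\Delta_+\}.
\]
For $\lam\in\Lam$ put $\lam^*=-w_0\lam$, where $w_0$ is the longest element of $W$.

Let $X$ be a stable curve of genus $g$ with $n$ marked points. We consider $G$-opers on $X$ with logarithmic poles at the marked points and at the nodes (see \ref{ss:opers}). An oper is called \emph{dormant} if its $p$-curvature vanishes. The residue of a dormant oper at a marked point equals $[\lam+\rho]$ for a unique $\lam\in\Lam$. Denote by
\[
Z(X;\lam_1,\dots,\lam_n)
\]
the scheme of dormant opers with residues $[\lam_1+\rho],\dots,[\lam_n+\rho]$. It is finite, and the problem is to find its length.

\subsection{}
For $G=PGL_2$ this problem arose in the $p$-adic Teichm\"uller theory of Mochizuki \cite{Moc99}, who solved it by degeneration of the curve. In genus two without marked points the answer is $(p^3-p)/24$; see also \cite{LP08,Oss07}.

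For $G=PGL_m$ and $n=0$, Joshi and Pauly \cite{JP15} proved finiteness and related dormant opers to Frobenius-destabilized vector bundles and to Quot schemes. Joshi \cite{Jos17} conjectured a closed formula for the length, and pointed out its resemblance to the Verlinde formula. Wakabayashi proved this conjecture for $p$ large compared with $m$ and $g$ \cite{Wak14,Wak22}. In \cite{Wak22} he also constructed the moduli of dormant opers over stable curves for general $G$, and for classical groups he arranged the degrees into a fusion ring.

\subsection{}
The fusion ring itself has not been identified. Even for $PGL_m$, its structure constants seem to be known only in special cases, such as $m=2$, or $p\leq7$ \cite{MW25}. The Quot scheme method is tied to vector bundles. To our knowledge no general formula has been obtained for the orthogonal, symplectic or exceptional groups, with or without marked points.

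\subsection{}
In this paper we solve the problem for every $G$ and every $p>h$. Let $V_\lam$ be the irreducible representation with highest weight $\lam$ of the complex Langlands dual group of $G$. Let $V_\lam^\kappa$ be its weight spaces and $\chi_\lam$ its character. Put
\[
T_p=\Hom(P\che,\mu_p(\mathbb{C})),\qquad
\Pi(\zeta)=\prod_{\alpha\in\Delta}(1-\zeta(\alpha\che))\quad(\zeta\in T_p),
\]
and let $T_p^{\reg}$ be the set on which $\Pi\neq0$.

\begin{Th}\label{Th:main}
For every stable $n$-pointed curve $X$ of genus $g$ over $k$ and all $\lam_1,\dots,\lam_n\in\Lam$,
\[
\length Z(X;\lam_1,\dots,\lam_n)
=\sum_{\zeta\in T_p^{\reg}/W}
\left(\frac{p^l}{\Pi(\zeta)}\right)^{g-1}\prod_{i=1}^n\chi_{\lam_i}(\zeta).
\]
\end{Th}

For $G=PGL_m$ and $n=0$ this is Joshi's formula, now for all $p>m$. Write $N(\lam_1,\lam_2,\lam_3)$ for the length when $g=0$ and $n=3$.

\begin{Co}\label{Co:main}
\begin{enumerate}
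\item For $\lam,\mu,\nu\in\Lam$,
\[
N(\mu,\lam,\nu^*)=\sum_{w\in W_p}(-1)^{\ell(w)}\dim V_\lam^{\,w(\nu+\rho)-(\mu+\rho)}.
\]
\item Let $G$ be simply laced. Then $|P\che/Q\che|^g\cdot\length Z(X;\lam_1,\dots,\lam_n)$ is the dimension of the space of complex conformal blocks of the same type, of genus $g$, level $p-h$ and weights $\lam_1,\dots,\lam_n$.
\end{enumerate}
\end{Co}

The numbers in (1) are the fusion coefficients of Georgiev and Mathieu \cite{GM94} for tilting modules of the dual group in characteristic $p$. Thus the fusion ring of dormant opers is the part of that ring spanned by the weights in $Q\che$.

\subsection{}
The level $p-h$ in Corollary \ref{Co:main} is congruent to the critical level, and one ingredient of our proof comes from the critical level in characteristic zero. There the endomorphism ring $R^\lam$ of a Weyl module is the ring of functions on opers without monodromy (Frenkel and Gaitsgory \cite{FG07}). Arakawa \cite{Ara07} obtained the irreducible characters from the Hilbert series of $R^\lam$ and the freeness of the Weyl module over it, by specializing at the graded oper.

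We take over this ring, and our use of its Hilbert series resembles his, although no module over the affine algebra will be needed. We construct $R^\lam$ in characteristic $p$, find the same Hilbert series, and prove a freeness theorem for it (Theorem \ref{Th:ring}). The argument for freeness is adapted from Feigin, Frenkel and Rybnikov \cite{FFR10}. It gives a free family of opers on $\PP$ of rank $\dim V_\lam$, in which one residue varies. The generic fibre of this family defines a $W$-invariant character, and the dormant opers lie in its special fibres.

The main new step is Theorem \ref{Th:three}, which recovers the length of the dormant locus from the generic fibre as an alternating sum over $W_p$. It rests on an affine version of a classical identity between cycles on the Steinberg variety (cf.\ \cite{KL80,CG97}). The link with connections is an elementary case of the nonabelian Hodge correspondence in characteristic $p$ \cite{OV07,CZ15}. The passage from three points to arbitrary curves follows \cite{Moc99,Wak22}. We prove what we need from it, since we require flatness for all $G$ and all $p>h$.

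\section{Rings of opers, specialization and the Verlinde formula}

\subsection{Opers on stable curves}\label{ss:opers}
Let $\g=\bigoplus_j\g(j)$ be the grading by height, and let $f$ be a sum of nonzero root vectors for the negative simple roots. As $p>h$, the prime $p$ is very good. Hence $\g$ has a nondegenerate invariant form, and Kostant's results hold in the following form (see \cite[\S3]{Ric17}). The map $\ad f$ is injective on $\fb$. All elements of $f+\fb$ are regular. The space $[f,\fn]$ has a complement in $\fb$ with a basis $e_i\in\g(d_i-1)$, where $d_1,\dots,d_l\geq2$ are the degrees of $W$, and $f+\sum ke_i\to\fc$ is an isomorphism. We make all choices over $\Fp$. Let $P_i$ be the invariant polynomial of degree $d_i$ with $P_i(f+\sum v_je_j)=v_i$. Then
\begin{equation}\label{eq:P}
P_i(x^{[p]})=P_i(x)^p\qquad(x\in\g),
\end{equation}
as one checks on $\ft$.

Let $X/S$ be a stable curve with marked points $x_1,\dots,x_n$, and put $\omega=\omega_{X/S}(\sum x_i)$. \'Etale locally, $\omega^{-1}$ is generated by a derivation $\partial$ with $\partial^p=\partial$. One takes $x\partial_x-y\partial_y$ at a node. Elsewhere one takes $z\partial_z$, for a coordinate $z$ which is a unit or the equation of a marked point. A \emph{logarithmic connection} on a $G$-torsor $\cE$ is locally an operator $D=\partial+A$ with $A\in\g\otimes\cO_X$. Its \emph{residue} at $x_i$ is $[A(x_i)]$. Its \emph{$p$-curvature} is the horizontal section of $\ad\cE\otimes\omega^p$ given locally by $\psi=D^p-D$.

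An \emph{oper} \cite{BD05} is a logarithmic connection together with a $B$-reduction $\cE_B$ such that $A\in f+\fb\otimes\cO_X$ in some local frame of $\cE_B$. The usual induction on the height shows that there is a unique such frame in which
\begin{equation}\label{eq:can}
D=\partial+f+\sum_iv_ie_i,\qquad v_i\in\cO_X.
\end{equation}
If $\partial$ is replaced by $\partial'=u\partial$, then $v_i$ is replaced by
\begin{equation}\label{eq:change}
u^{d_i}v_i+\bigl(\text{a $\partial'$-differential polynomial in $\partial'u/u$ and the $u^{d_j}v_j$ with $d_j<d_i$}\bigr).
\end{equation}
Since $H^1(\omega^d)=0$ for $d\geq2$, the opers form an iterated affine bundle $\Op\to S$. It is smooth and affine, of relative dimension
\begin{equation}\label{eq:dim}
\sum_ih^0(\omega^{d_i})=(g-1)\dim G+n\dim B.
\end{equation}

\begin{Lem}\label{Lem:vanish}
Let $\cE$ be an oper on a stable curve over $k$, and $C$ a component of the normalization. On $C$, the bundle $\ad\cE/\ad\cE_B$ has no nonzero section, and $\ad\cE$ has no nonzero horizontal section.
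\end{Lem}

\begin{proof}
The height filtration of $\ad\cE$ has quotients $\g(j)\otimes\omega^j$, and $\omega$ has positive degree on $C$. This gives the first assertion. The lowest component of a nonzero horizontal section is killed by $\ad f$. So it lies in $\g(j)\otimes\omega^j$ with $j<0$, which is impossible.
\end{proof}

\subsection{The $p$-curvature of an oper}
Give the weight $d_j$ to $v_j$ and to all its derivatives $\partial^mv_j$.

\begin{Lem}[cf.\ \cite{Moc99,JP15,Wak22}]\label{Lem:bound}
For the oper \eqref{eq:can}, $P_i(\psi)-v_i^p$ is a polynomial in the $\partial^mv_j$ all of whose terms have weight less than $pd_i$.

In particular, suppose that the $v_j$ lie in a field with a nonarchimedean absolute value such that $|\partial u|\leq|u|$ for all $u$. If $|P_i(\psi)|\leq1$ for all $i$, then $|v_i|\leq1$ for all $i$.
\end{Lem}

\begin{proof}
Put $A=f+\sum v_ie_i$ and $\psi_\hbar=(\hbar\partial+A)^p-\hbar^{p-1}(\hbar\partial+A)$. Conjugation by the cocharacter $\rho$ shows that $P_i(\psi_\hbar)$ is homogeneous of weight $pd_i$ if $\hbar$ has weight $1$. At $\hbar=0$ it equals $v_i^p$, by \eqref{eq:P}. For the second assertion, choose $i$ with $|v_i|^{1/d_i}$ maximal. If $|v_i|>1$, then $|P_i(\psi)|=|v_i|^p>1$.
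\end{proof}

The matrix $A(x_i)$ of a dormant oper is regular and satisfies $A(x_i)^{[p]}=A(x_i)$. It is therefore conjugate to a regular element of $P\che/pP\che\subset\ft$. As $p$ does not divide $|P\che/Q\che|$, we have $P\che/pP\che=(\rho+Q\che)/pQ\che$. The group $W_p$ acts simply transitively on the alcoves. Hence $W$ acts freely on the regular elements of $P\che/pP\che$, and the $\lam+\rho$ with $\lam\in\Lam$ represent the orbits. In particular the centralizer of $\lam+\rho$ in $G$ is $T$. By \eqref{eq:P}, the functions $P_j(A(x_i))$ on the scheme of dormant opers satisfy $x^p=x$. So this scheme is the disjoint union of the $Z(X;\lam_1,\dots,\lam_n)$, also in families.

\subsection{Normal forms}\label{ss:normal}
Let $R$ be a $k$-algebra, $c\in P\che$, and let $D=t\partial_t+c+O(t)$ be a logarithmic connection over $R[[t]]$. Put $D_0=t\partial_t+c$. Then $\ad D_0$ acts on $t^j\g_\alpha$ by $j+\bra c,\alpha\ket$, where we allow $\alpha=0$. Gauge transformations congruent to $1$ modulo $t$ remove, order by order, all terms on which this scalar is nonzero. We obtain a frame in which
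\[
D=D_0+\beta,\qquad [D_0,\beta]=0,\qquad\beta\in t\g[[t]].
\]
We call such a frame \emph{normal}. Since $D^{p^m}=D_0+\beta^{[p^m]}$ tends to $D_0$, two normal frames differ by an element of the centralizer of $D_0$. The connection is dormant if and only if $\beta=0$. Moreover
\[
t^cDt^{-c}=t\partial_t+\tilde\beta,\qquad\tilde\beta=\Ad(t^c)\beta\in\g((t^p)).
\]

Now let $c=\lam+\rho$ with $\lam\in\Lam$. As $|\bra c,\alpha\ket|<p$, we have $\tilde\beta\in\g[[t^p]]$. The constant term $\tilde\beta(0)$ consists of the components of $\beta$ in the spaces $t^{\bra c,\alpha\ket}\g_{-\alpha}$ with $\alpha\in\Delta_+$. The centralizer of $D_0$ in $G[[t]]$ is $G[[t]]\cap t^{-c}G((t^p))t^c$. Its elements have constant term in $T$, so they lie in the big cell. Factoring them into root subgroups, one finds that the centralizer is $t^{-c}It^c$, where $I$ is the Iwahori subgroup
\[
I=\{\gamma\in G[[t^p]];\ \gamma(0)\in B_-\}.
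\]
We say that a logarithmic connection is \emph{of type $\lam$} if its residue is $[\lam+\rho]$ and $\tilde\beta(0)=0$. This does not depend on the normal frame. A dormant connection with residue $[\lam+\rho]$ is of type $\lam$.

\begin{Lem}\label{Lem:hecke}
Logarithmic connections of type $\lam$ over $R[[t]]$ are equivalent to connections without pole together with a Borel reduction of the fibre at $t=0$. The equivalence is the identity over $R((t))$.
\end{Lem}

\begin{proof}
A connection without pole is a logarithmic connection with $c=0$. Its normal frames form a $G[[t^p]]$-torsor, and in each of them it reads $t\partial_t+\tilde\beta$ with $\tilde\beta\in t^p\g[[t^p]]$. A Borel reduction of the fibre reduces this torsor to $I$. So both sides consist of an $I$-torsor and a section $\tilde\beta$ of the associated bundle with fibre $t^p\g[[t^p]]$. They are related by the gauge transformation $t^{\lam+\rho}$.
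\end{proof}

\subsection{The ring $R^\lam$}
Consider the opers \eqref{eq:can} on the formal disc, with $\partial=t\partial_t$ and
\[
v_i=P_i(\lam+\rho)+\sum_{j\geq1}v_{i,j}t^j.
\]
Put $\deg v_{i,j}=j$. Conjugate the constant term to $\lam+\rho$ by a fixed element of $G$, and carry out the reduction of \ref{ss:normal}. At the order $t^j$ we use a product of elements of the form $x_\alpha(ut^j)$ and $\varpi(1+ut^j)$, where $x_\alpha$ is a root subgroup and $\varpi$ a fundamental coweight. This procedure commutes with rescaling of $t$. Hence, for $\alpha\in\Delta_+$, the component of $\tilde\beta(0)$ in $\g_{-\alpha}$ is a homogeneous polynomial $F_\alpha$ of degree $\bra\lam+\rho,\alpha\ket$. The ring of functions on the opers of type $\lam$ is
\[
R^\lam=k[v_{i,j};\ j\geq1]/(F_\alpha;\ \alpha\in\Delta_+).
\]

\begin{Th}\label{Th:ring}
\begin{enumerate}
\item The $F_\alpha$ and the $v_{i,j}$ with $j\geq d_i$ have no common zero other than the origin.
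\item The ring $R^\lam$ is free of rank $\dim V_\lam$ over $k[v_{i,j};\ j\geq d_i]$, and
\[
\ch R^\lam=\frac{\prod_{\alpha\in\Delta_+}(1-q^{\bra\lam+\rho,\alpha\ket})}{\prod_{j\geq1}(1-q^j)^l}.
\]
\end{enumerate}
\end{Th}

\begin{proof}
(1) A common zero is an oper of type $\lam$ in which each $v_i$ is a polynomial in $t$ of degree less than $d_i$. By Lemma \ref{Lem:bound}, $P_i(\psi)$ is a polynomial of degree less than $pd_i$. On the other hand, $\psi$ is conjugate over $k((t))$ to $\tilde\beta^{[p]}-\tilde\beta\in t^p\g[[t]]$. So $P_i(\psi)$ is divisible by $t^{pd_i}$, and hence it is zero. Lemma \ref{Lem:bound}, applied to the absolute value at $t=\infty$, shows that the $v_i$ are constant.

(2) There are $|\Delta_+|$ variables $v_{i,j}$ with $1\leq j<d_i$, and their degrees are the heights $\bra\rho,\alpha\ket$ of the positive roots. By (1), the $F_\alpha$ restrict to a homogeneous system of parameters in these variables, hence to a regular sequence. This gives the freeness and the Hilbert series. The rank is $\prod_{\alpha\in\Delta_+}\bra\lam+\rho,\alpha\ket/\bra\rho,\alpha\ket=\dim V_\lam$.
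\end{proof}

This is the Hilbert series of the endomorphism ring of the Weyl module in \cite{Ara07,FG07}.

\subsection{A free family of opers on the projective line}\label{ss:family}
Take the coordinates $t$ and $z=1/(1-t)$ on $\PP$. Mark the points $z=0,1,\infty$, that is, $t=\infty,0,1$. Let $Y^\lam$ be the scheme of pairs consisting of an oper on this curve which is of type $\lam$ at $t=0$, and an element $\xi\in\ft$ such that the residue at $z=0$ is $[\xi]$.

\begin{Pro}\label{Pro:free}
The ring of functions on $Y^\lam$ is free of rank $\dim V_\lam$ over $k[\ft]$.
\end{Pro}

\begin{proof}
Use $\partial=t\partial_t$. By \eqref{eq:change} with $u=1-t$, the opers on our curve are given by
\[
v_i=(1-t)^{-d_i}\sum_{j=0}^{d_i}q_{i,j}t^j .
\]
The $q_{i,0}$ are fixed by the residue at $t=0$, and the residue at $z=0$ has the coordinates $P_i=q_{i,d_i}$. Put $\deg q_{i,j}=j$. Then $v_{i,j}$ has degree at most $j$. Its part of degree $j$ is $q_{i,j}$ if $j\leq d_i$, and zero otherwise. By Theorem \ref{Th:ring}, the top degree parts of the $F_\alpha$, together with the $q_{i,d_i}$, form a homogeneous system of parameters of $k[q_{i,j};\ j\geq1]$. So this ring is free of rank $\dim V_\lam$ over the polynomial ring in the $F_\alpha$ and the $q_{i,d_i}$. Now set $F_\alpha=0$ and change the base along $\ft\to\fc$.
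\end{proof}

Apply Lemma \ref{Lem:hecke} at $z=1$. Each point of $Y^\lam$ then gives a $G$-torsor $\cF$ on $\PP$, a connection on it with logarithmic poles at $0$ and $\infty$ only, and a Borel reduction of the fibre $\cF_1$. We regard the connection as an operator $D$ lifting the vector field $z\partial_z$. Its values $D(0)$ and $D(\infty)$ lie in the fibres of $\ad\cF$, and the residues are $[D(0)]$ and $[-D(\infty)]$. The oper has the class $\rho$ in $\pi_1(G)=P\che/Q\che$, and we have modified it by $\pm(\lam+\rho)$. So $\cF$ has the trivial class.

The $p$-curvature $\psi=D^p-D$ is a section of $\ad\cF$ on $\PP$. Therefore $[\psi]$ is constant, and equal to $[\xi^{[p]}-\xi]$. Let
\[
\ft^\circ=\{\xi\in\ft;\ \bra\xi,\alpha\ket\notin\Fp\text{ for all }\alpha\in\Delta\}.
\]
Over $\ft^\circ$ the element $\xi^{[p]}-\xi$ is regular. The frames in which $\psi=\xi^{[p]}-\xi$ then form a $T$-reduction of $\cF$ preserved by $D$. Its degree $\kappa\in Q\che$ is locally constant. Here the root line bundle for $\alpha$ is $\cO(\bra\kappa,\alpha\ket)$. In this reduction $D=z\partial_z+\xi$ on $\mathbb{A}^1$, and
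\begin{equation}\label{eq:infty}
D(\infty)=\xi+\kappa.
\end{equation}
Let $m_\lam(\kappa)$ be the degree over $\ft^\circ$ of the part of $Y^\lam$ on which the reduction has degree $\kappa$. The group $W$ acts on $Y^\lam$ through $\xi$, and $w$ replaces $\kappa$ by $w\kappa$. Together with Proposition \ref{Pro:free} this gives
\begin{equation}\label{eq:m}
m_\lam(w\kappa)=m_\lam(\kappa)\quad(w\in W),\qquad\sum_\kappa m_\lam(\kappa)=\dim V_\lam.
\end{equation}

\subsection{An identity on the affine Steinberg stack}
Fix $\mu,\nu\in\Lam$, and put $a=\mu+\rho$ and $b=\nu+\rho$. Let $\cB$ be the stack of pairs $(\cF,D_0)$, where $\cF$ is a $G$-torsor of trivial class on $\PP$ and $D_0$ is a lift of $z\partial_z$ with
\[
D_0^p=D_0,\qquad[D_0(0)]=[a],\qquad[D_0(\infty)]=[b].
\]
Use Cartier descent on $\mathbb{G}_m$, and the normal frames of \ref{ss:normal} at $0$ and $\infty$. This identifies $\cB$ with the neutral component of the stack of $G$-torsors on the $z^p$-line with Iwahori structures at $0$ and $\infty$. So $\cB$ is smooth and irreducible of dimension $-l$.

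By the Birkhoff decomposition (see \cite[\S1]{HNY13}), the $k$-points of $\cB$ form a locally finite stratification indexed by $W_p$. The point $w$ is induced from the $T$-torsor of degree $wb-a$, with $D_0=z\partial_z+a$ on $\mathbb{A}^1$. Its automorphism group is $T\ltimes U_w$ with $U_w$ unipotent. The Lie algebra $\fu_w$ of $U_w$ is the sum of the lines
\begin{equation}\label{eq:u}
z^{pm-\bra a,\alpha\ket}\g_\alpha\quad\text{with}\quad
\bra a,\alpha\ket<pm<\bra wb,\alpha\ket .
\end{equation}
These lines correspond to the $\ell(w)$ affine root hyperplanes separating $a$ from $wb$. The point $w=1$ is open.

Let $\cS$ be the stack of triples $(\cF,D_0,\phi)$, where $(\cF,D_0)\in\cB$ and $\phi$ is a section of $\ad\cF$ commuting with $D_0$. We identify $\cB$ with the closed substack $\phi=0$. Let $\epsilon\in\ft$ be the value of $\phi(0)$ in a frame in which $D_0(0)=a$. Fix a regular element $\epsilon_0\in\ft$, and let $\cS'\subset\cS$ be the substack on which $\epsilon=s\epsilon_0$ with $s\in\mathbb{A}^1$.

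Where $s\neq0$, the frames in which $\phi=\epsilon$ form a $T$-reduction preserved by $D_0$. Its degree is $wb-a$ for a locally constant $w\in W_p$. Thus this part of $\cS'$ is the disjoint union of copies of $\mathbb{G}_m\times BT$ indexed by $W_p$. Let $\Gamma_w$ be the closure of the copy with index $w$. It is integral of dimension $1-l$. Let $[\Gamma_w]_0$ be the cycle of the divisor $s=0$ on it. The family $(\Gamma_w)$ is locally finite.

\begin{Pro}\label{Pro:cycle}
As cycles on $\cS$,
\[
\sum_{w\in W_p}(-1)^{\ell(w)}[\Gamma_w]_0=[\cB].
\]
\end{Pro}

\begin{proof}
The locus $s=0$ is stratified by the stacks $[\fu_x/T\ltimes U_x]$ with $x\in W_p$. Each is irreducible of dimension $-l$. Their closures $L_x$ are therefore its irreducible components, and $L_1=\cB$. Write $[\Gamma_w]_0=\sum_xc_{w,x}[L_x]$. Over the open point of $\cB$ we have $\cS'=\Gamma_1=\mathbb{A}^1\times BT$. Hence $c_{w,1}=\delta_{w,1}$.

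Let $x\neq1$. Some wall of the alcove containing $xb$ separates it from $a$. Let $\sigma$ be the simple reflection of $W_p$ such that $x\sigma b$ lies in the adjacent alcove across this wall. It suffices to prove that
\begin{equation}\label{eq:pair}
c_{w,x}=c_{w\sigma,x}\qquad\text{for all }w\in W_p.
\end{equation}
Enlarge the Iwahori structure at $\infty$ to the minimal parahoric structure of type $\sigma$. This gives a $\PP$-bundle $\cB\to\cB_\sigma$. A point of $\cS$ is the same as a point of $\cB_\sigma$, an infinitesimal automorphism $\phi$ of it, and a zero of the vector field which $\phi$ induces on the fibre $\PP$.

Consider the open substack of $\cS$ on which this vector field is not identically zero. There its zeros form a finite flat cover of degree two. Let $\iota$ be the involution of this cover. It preserves $\epsilon$. Where $s\neq0$ it exchanges the two $T$-fixed points of the fibre, so it exchanges $\Gamma_w$ and $\Gamma_{w\sigma}$. Where $s=0$ the vector field is nilpotent and has a double zero, so $\iota$ fixes all points.

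By the choice of $\sigma$, one of the lines \eqref{eq:u} in $\fu_x$ is the simple affine root space of type $\sigma$ at $\infty$. Hence the generic point of $L_x$ lies in our open substack. It is fixed by $\iota$, and \eqref{eq:pair} follows.
\end{proof}

\subsection{Specialization to the dormant locus}

\begin{Th}\label{Th:three}
For $\lam,\mu,\nu\in\Lam$,
\[
N(\mu,\lam,\nu^*)=\sum_{w\in W_p}(-1)^{\ell(w)}m_\lam\bigl(w(\nu+\rho)-(\mu+\rho)\bigr).
\]
\end{Th}

\begin{proof}
Let $y$ run over the closed points of $Y^\lam$ with $\xi=a$ and $[D(\infty)]=[b]$. The scheme $Z=Z(\PP;\mu,\lam,\nu^*)$ is the part supported at these points of the subscheme $\{\xi=a,\ \psi=0\}$ of $Y^\lam$.

Pull $Y^\lam$ back to $\Spec k[[s]]$ along $\xi=a+s\epsilon_0$. By Proposition \ref{Pro:free}, the result is a disjoint union of local schemes which are finite and free over $k[[s]]$. Let $Y_y$ be the one with closed point $y$. Let $d_w(y)$ be the length over $k((s))$ of the part of its generic fibre on which $\kappa=wb-a$. By \eqref{eq:infty}, every point of the generic fibre with $\kappa=wb-a$ specializes to one of our points $y$. Hence $\sum_yd_w(y)=m_\lam(wb-a)$, and it suffices to prove that
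\begin{equation}\label{eq:local}
\length_yZ=\sum_{w\in W_p}(-1)^{\ell(w)}d_w(y).
\end{equation}

\emph{Step 1: equations for opers.}
Let $\cE$ be the logarithmic connection on the three-pointed line underlying the oper $y$. Its deformations are governed by the hypercohomology $\mathbb{H}^\bullet$ of $\ad\cE\to\ad\cE\otimes\omega$. Lemma \ref{Lem:vanish} gives $\mathbb{H}^0=0$. By Serre duality, $\mathbb{H}^2$ is dual to the space of horizontal sections of $\ad\cE$ vanishing at the marked points, so $\mathbb{H}^2=0$. As $\deg\omega=1$, we get $\dim\mathbb{H}^1=\dim G$. Thus the universal deformation ring $\tilde O$ of $\cE$ is a power series ring in $\dim G$ variables.

By Lemma \ref{Lem:vanish} again, the reduction $\cE_B$ extends to a deformation in at most one way. So the completed local ring of $\Op$ at $y$ is a quotient of $\tilde O$. It is regular of dimension $|\Delta_+|+2l$, by \eqref{eq:dim}. It therefore has the form $\tilde O/(\theta)$, where
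\[
\theta=(\theta_1,\dots,\theta_r),\qquad r=|\Delta_+|-l.
\]
Let $O$ be the quotient of $\tilde O$ classifying the deformations of type $\lam$ at $z=1$. Since $\ft\to\fc$ is \'etale at $a$, the completed local ring of $Y^\lam$ at $y$ is $O/(\theta)$.

\emph{Step 2: comparison with $\cS$.}
By Lemma \ref{Lem:hecke}, $O$ classifies the deformations of the pair $(\cF,D)$ of \ref{ss:family} together with the Borel reduction of $\cF_1$. At $y$ we have $[\psi]=[a^{[p]}-a]=[0]$. Hence $\psi$ is nilpotent for every deformation over an Artinian ring. The operators
\[
D^{p^m}=D+\psi+\psi^{[p]}+\dots+\psi^{[p^{m-1}]}
\]
therefore stabilize to an operator $D_0$ with $D_0^p=D_0$. The difference $\phi=D-D_0$ is nilpotent and commutes with $D_0$. By \eqref{eq:P}, the classes $[D_0(0)]$ and $[D_0(\infty)]$ are constant in the deformation, so they equal $[a]$ and $[b]$. Conversely, a pair $(D_0,\phi)$ with $\phi$ nilpotent is recovered in this way from $D=D_0+\phi$. Under this bijection $\xi=a+\epsilon$, and $\psi=\phi^{[p]}-\phi$ vanishes if and only if $\phi$ does.

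Let $\cS^\sharp\to\cS$ be the $G/B$-bundle of Borel reductions of $\cF_1$. We have shown that $O$ is the universal deformation ring of a point of $\cS^\sharp$ without infinitesimal automorphisms. So $O$ is the completed local ring of an \'etale chart of $\cS^\sharp$. In particular $\Spec O\to\cS$ is flat with regular fibres.

Let $O'$, $M_w$ and $M$ be the quotients of $O$ defining the preimages of $\cS'$, $\Gamma_w$ and $\cB$. They have the following properties.
\begin{enumerate}
\item[(a)] We have $\Spec O'/(\theta)=Y_y$, and $M/(\theta)$ is the local ring of $Z$ at $y$.
\item[(b)] The ring $M$ is zero or regular of dimension $r$.
\item[(c)] The ring $M_w$ is zero or equidimensional of dimension $r+1$, and it has no $s$-torsion. The ring $M_w[1/s]$ is regular, and it is a direct factor of $O'[1/s]$.
\item[(d)] The $k[[s]]$-rank of $M_w/(\theta)$ is $d_w(y)$. Indeed, where $s\neq0$, the $T$-reductions defined by $\phi$ and by $\psi$ coincide.
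\end{enumerate}

\emph{Step 3: multiplicities.}
Write $\chi(\theta;-)$ for the Euler characteristic of Koszul homology. By (a), the ideal $(\theta,s)$ of $O'$ is primary for the maximal ideal. On finitely generated $O'/(s)$-modules of dimension at most $r$, the function $\chi(\theta;-)$ is additive, and it vanishes on modules of dimension less than $r$ \cite[Ch.~IV]{Ser00}. So it depends only on the associated cycle of dimension $r$. Pulling back Proposition \ref{Pro:cycle}, we obtain
\begin{equation}\label{eq:chi}
\chi(\theta;M)=\sum_w(-1)^{\ell(w)}\chi(\theta;M_w/sM_w).
\end{equation}
By (a) and (b), the left side equals $\length_yZ$. Since $M_w$ has no $s$-torsion,
\[
\chi(\theta;M_w/sM_w)=\chi(\theta,s;M_w)=\sum_i(-1)^i\rank_{k[[s]]}H_i(\theta;M_w).
\]
At each zero of $\theta$ in $\Spec M_w[1/s]$, the local ring is regular of dimension $r$ by (c), and $\theta$ is a system of parameters. So only $i=0$ contributes, and by (d) the sum equals $d_w(y)$. Thus \eqref{eq:chi} is \eqref{eq:local}.
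\end{proof}

\subsection{Flatness and factorization}

\begin{Pro}\label{Pro:flat}
The stack of dormant opers is finite and flat over $\Mbar$.
\end{Pro}

\begin{proof}
Let $S$ be an \'etale chart of $\Mbar$, and let $Z\subset\Op$ be the closed subscheme $\psi=0$. It is affine of finite type over $S$. Consider a stable curve over a discrete valuation ring, with a dormant oper on its generic fibre. By Lemma \ref{Lem:bound}, the local coefficients $v_i$ are integral at the generic points of the special fibre. That fibre is reduced, so the $v_i$ are regular, and the oper extends. Hence $Z\to S$ is proper, and so finite.

Let $y\in Z$ be a closed point, given by an oper $\cE$ on a curve $X$ with $\delta$ nodes. Let $\fm$ be the maximal ideal of the local ring of $\Op$ at $y$, and $J$ the ideal of $Z$. Let $H$ be the space of horizontal sections of $\ad\cE\otimes\omega^p$ on $X$. Modulo $\fm J$, the $p$-curvature of the universal oper is an element of $H\otimes J/\fm J$, and its coefficients span $J/\fm J$. So $J$ is generated by $\dim H$ elements. We claim that
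\begin{equation}\label{eq:H}
\dim H\leq(g-1)\dim G+n\dim B.
\end{equation}
By \eqref{eq:dim} and finiteness, this implies that $Z$ is a local complete intersection of dimension $\dim S$. As $S$ is regular, $Z$ is then flat over $S$.

Let $C$ be a component of the normalization of $X$, of genus $\gamma$ and with $m$ special points. Let $C'$ be its Frobenius twist, and $E'\subset C'$ the divisor of special points. The horizontal sections of $\ad\cE|_C$ form a vector bundle $\cK$ of rank $\dim G$ on $C'$. Let $\cK^0\subset\cK$ consist of the horizontal sections that vanish at the special points.

Use a normal frame at a special point, with coordinate $t$ and with $c$ as in \ref{ss:normal}. There $\cK$ is generated by $\ft$ and, for $\alpha\in\Delta_+$, by $t^{\bra c,\alpha\ket}\g_{-\alpha}$ and $t^{p-\bra c,\alpha\ket}\g_\alpha$. For $\cK^0$ one replaces $\ft$ by $t^p\ft$. Two facts follow. First, the Frobenius pullback of $\cK$ has colength $pm|\Delta_+|$ in $\ad\cE|_C$, so $\deg\cK=-m|\Delta_+|$. Second, the invariant form gives a perfect pairing $\cK\otimes\cK^0\to\cO_{C'}(-E')$.

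The horizontal sections of $\ad\cE\otimes\omega^p$ on $C$ that vanish at the special points form the space $H^0(\cK^0\otimes\Omega_{C'}(E'))=H^1(\cK)^*$. As $H^0(\cK)=0$ by Lemma \ref{Lem:vanish}, this space has dimension $(\gamma-1)\dim G+m|\Delta_+|$. The value of an element of $H$ at a marked point or a node lies in the centralizer of a regular element, which has dimension $l$. Therefore
\[
\dim H\leq l(n+\delta)+\sum_C\bigl((\gamma-1)\dim G+m|\Delta_+|\bigr).
\]
Since $\sum_C(\gamma-1)=g-1-\delta$ and $\sum_Cm=n+2\delta$, this is \eqref{eq:H}.
\end{proof}

Let $\tilde X$ be obtained from $X$ by normalizing one node and marking its two preimages. The generator $x\partial_x-y\partial_y$ restricts to $x\partial_x$ on one branch and to $-y\partial_y$ on the other. By the uniqueness of the form \eqref{eq:can}, a family of opers on $X$ is the same as a family of opers on $\tilde X$ with opposite residues at the two new points. One is dormant if and only if the other is. Since $[-(\mu+\rho)]=[\mu^*+\rho]$, we get an isomorphism of schemes
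\begin{equation}\label{eq:glue}
Z(X;\lam_1,\dots,\lam_n)\cong\coprod_{\mu\in\Lam}Z(\tilde X;\lam_1,\dots,\lam_n,\mu,\mu^*).
\end{equation}
If $\tilde X$ is disconnected, each term is the product of the schemes for its two components.

\subsection{Proof of Theorem \ref{Th:main} and Corollary \ref{Co:main}}
For $x\in P\che$ and $\zeta\in T_p$ put $A_x(\zeta)=\sum_{w\in W}(-1)^{\ell(w)}\zeta(wx)$. This is anti-invariant in $x$ under $W_p$. On $T_p^{\reg}$ we have $\chi_\mu=A_{\mu+\rho}/A_\rho$, $\overline{\chi_\mu}=\chi_{\mu^*}$ and $\Pi=|A_\rho|^2$. By Fourier transform on $P\che/pP\che$, the $A_{\mu+\rho}$ with $\mu\in\Lam$ form an orthogonal basis of the anti-invariant functions on $T_p$, and $\sum_{\zeta\in T_p}|A_{\mu+\rho}(\zeta)|^2=p^l|W|$. Anti-invariant functions vanish outside $T_p^{\reg}$. On $T_p^{\reg}$ the group $W$ acts freely, by the alcove argument for the dual root system. So the matrix $(p^{-l/2}A_{\mu+\rho}(\zeta))$, indexed by $\Lam\times T_p^{\reg}/W$, is square and unitary. That is,
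\begin{equation}\label{eq:orth}
\sum_{\zeta\in T_p^{\reg}/W}\frac{\Pi(\zeta)}{p^l}\chi_\mu(\zeta)\chi_{\nu^*}(\zeta)=\delta_{\mu,\nu},
\qquad
\sum_{\mu\in\Lam}\chi_\mu(\zeta)\chi_{\mu^*}(\zeta')=\delta_{\zeta,\zeta'}\frac{p^l}{\Pi(\zeta)}.
\end{equation}

For a finitely supported $W$-invariant function $m$ on $Q\che$, put $\hat m(\zeta)=\sum_\kappa m(\kappa)\zeta(\kappa)$. Then $\hat mA_x=\sum_\kappa m(\kappa)A_{x+\kappa}$. Moving each $x+\kappa$ to the fundamental alcove gives, on $T_p^{\reg}$,
\begin{equation}\label{eq:KW}
\hat m\,\chi_\mu=\sum_{\nu\in\Lam}\ \sum_{w\in W_p}(-1)^{\ell(w)}m\bigl(w(\nu+\rho)-(\mu+\rho)\bigr)\chi_\nu .
\end{equation}
By \eqref{eq:m} this applies to $m_\lam$, and Theorem \ref{Th:three} becomes
\begin{equation}\label{eq:ring}
\hat m_\lam\,\chi_\mu=\sum_{\nu\in\Lam}N(\mu,\lam,\nu^*)\chi_\nu .
\end{equation}

For $\lam=0$ the rank in Proposition \ref{Pro:free} is $1$. So \eqref{eq:m} forces $\hat m_0=1$, and \eqref{eq:ring} gives $N(\mu,0,\nu^*)=\delta_{\mu,\nu}$. The function $N$ is symmetric, because the automorphisms of $\PP$ permute the three points. Hence $N(0,\lam,\nu^*)=\delta_{\lam,\nu}$. Taking $\mu=0$ in \eqref{eq:ring}, we find that
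\[
\hat m_\lam=\chi_\lam\quad\text{on }T_p^{\reg}.
\]
Now compare \eqref{eq:ring} with \eqref{eq:KW} for $m(\kappa)=\dim V_\lam^\kappa$. This proves (1) of Corollary \ref{Co:main}. Also, by \eqref{eq:orth},
\begin{equation}\label{eq:three}
N(\lam_1,\lam_2,\lam_3)=\sum_{\zeta\in T_p^{\reg}/W}\frac{\Pi(\zeta)}{p^l}\chi_{\lam_1}(\zeta)\chi_{\lam_2}(\zeta)\chi_{\lam_3}(\zeta).
\end{equation}

As $\Mbar$ is connected, Proposition \ref{Pro:flat} shows that the length of $Z(X;\lam_1,\dots,\lam_n)$ does not depend on $X$. Choose $X$ with $3g-3+n$ nodes, so that its normalization consists of $2g-2+n$ three-pointed lines. Apply \eqref{eq:glue} at every node and \eqref{eq:three} on every line. By \eqref{eq:orth}, the sum over the weight at a node forces the classes $\zeta$ on its two branches to agree, and it contributes the factor $p^l/\Pi(\zeta)$. The total exponent of this factor is $(3g-3+n)-(2g-2+n)=g-1$. This proves Theorem \ref{Th:main}.

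Finally, let $G$ be simply laced. By the Verlinde formula \cite{Fal94,Bea96}, the space of conformal blocks of level $p-h$ has dimension
\[
\sum_\zeta\left(\frac{p^l\,|P\che/Q\che|}{\Pi(\zeta)}\right)^{g-1}\prod_i\chi_{\lam_i}(\zeta),
\]
where $\zeta$ runs over the regular $W$-orbits in $\Hom(P\che/pQ\che,\mathbb{C}^\times)$. This group is the product of $T_p$ and $\Hom(P\che/Q\che,\mathbb{C}^\times)$. The second factor is fixed by $W$, and it affects neither $\Pi$ nor the $\chi_{\lam_i}$. This proves (2) of Corollary \ref{Co:main}.

\begin{Rem}
Like Joshi's conjecture, Theorem \ref{Th:main} counts dormant opers with their multiplicities. The proof does not use reducedness of $Z(X;\lam_1,\dots,\lam_n)$, and we make no assertion about it.
\end{Rem}

\end{document}
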